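\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\exh}{\mathrm{ex}_{\mathrm{hom}}}

\title{The extremal number of two-dimensional complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
Brown, Erd\H{o}s and S\'os showed in 1973 that the number of edges needed to force a triangulated sphere in a 3-uniform hypergraph on $n$ vertices has order $n^{5/2}$. We prove that $O(n^{5/2})$ edges force a homeomorphic copy of any fixed two-dimensional simplicial complex. This settles a conjecture of Linial and of Keevash, Long, Narayanan and Scott, and it is the two-dimensional analogue of Mader's theorem on subdivisions.
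\end{abstract}

\maketitle

\section{Introduction}

A 3-uniform hypergraph can be regarded as a simplicial complex whose triangles are the edges of the hypergraph. For a finite two-dimensional complex $\cS$, let $\exh(n,\cS)$ be the largest number of edges in a 3-uniform hypergraph on $n$ vertices that has no subcomplex homeomorphic to $\cS$. The corresponding problem for graphs was solved by Mader \cite{M67}: a linear number of edges forces a subdivision of any fixed graph. Thus, up to a constant factor, every one-dimensional complex appears as soon as a circle does. Linial \cite{L08,L18} asked what happens in higher dimensions.

For the sphere, Brown, Erd\H{o}s and S\'os \cite{BES73} proved that the answer is $\Theta(n^{5/2})$. Kupavskii, Polyanskii, Tomon and Zakharov \cite{KPTZ} obtained the same answer for the torus and all other closed orientable surfaces, and Sankar \cite{S22} did so for the non-orientable ones. For an arbitrary complex $\cS$, Keevash, Long, Narayanan and Scott \cite{KLNS} proved the bound $O(n^{14/5})$, which Sankar \cite{S24} improved to $O(n^{8/3})$. The central conjecture in the area is that $\exh(n,\cS)=O(n^{5/2})$ for every $\cS$. It is Conjecture 1.2 in \cite{KLNS}, it is attributed to Linial in \cite{KPTZ}, and it is repeated in \cite{S22,S24}. Its analogue for random hypergraphs is a theorem of Gundert and Wagner \cite{GW}. We prove the conjecture.

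\begin{theorem}\label{thm:main}
For every finite two-dimensional simplicial complex $\cS$ there is a constant $c=c(\cS)$ such that every 3-uniform hypergraph with $n$ vertices and at least $cn^{5/2}$ edges contains a subdivision of $\cS$. Moreover, the subdivision can be chosen to have at most $(\log n)^{10}$ vertices.
\end{theorem}

Together with the lower bound for surfaces \cite[Theorem 1.3]{KPTZ}, this determines the extremal number up to a constant factor for a large class of complexes, which includes all complete 3-uniform hypergraphs on at least four vertices.

\begin{corollary}
If a finite two-dimensional complex $\cS$ contains a closed surface, then $\exh(n,\cS)=\Theta(n^{5/2})$.
\end{corollary}

Section \ref{sect:graphs} contains three lemmas about graphs. In Section \ref{sect:squares} we study 4-cycles that bound many discs, and in Section \ref{sect:bypass} we join such 4-cycles into long strips. Theorem \ref{thm:main} is deduced in Section \ref{sect:proof}.

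\subsection{Notation}
We identify a hypergraph with its set of edges and abbreviate $\{x,y,z\}$ to $xyz$. The link graph of $x$ in $\cH$ is $\cH_x$. Logarithms are natural, $n$ is always large, and inessential roundings are ignored. Throughout,
$$\ell=(\log n)^3\qquad\text{and}\qquad s=(\log n)^{10}.$$

\subsection{Outline of the proof}
A path from $p$ to $p'$ in $\cH_u\cap\cH_y$, joined to both $u$ and $y$, gives a disc bounded by the 4-cycle $(u,p,y,p')$. We call this disc the \emph{suspension} of the path. Suspensions are the building blocks in \cite{BES73,KPTZ}, and Sankar \cite{S24} showed that a typical 4-cycle in a link $\cH_x$ bounds many disjoint ones. We therefore try to subdivide $\cS$ into 4-cycles of a link.

Take two vertices $w,v$ at distance two in $\cH_x$. The vertices of $\cS$ will be common neighbors $y_1,\dots,y_t$ of $w$ and $v$. For every edge $ij$ of $\cS$ choose another common neighbor $v_{ij}$ of $y_i$ and $y_j$, and for every triangle choose a neighbor $u$ of $w$. The bipartite graph between the neighborhoods of $u$ and $v_{ij}$ contains the path $y_iwy_j$. It typically has large average degree, so it contains other paths from $y_i$ to $y_j$. Three such paths, joined to $u$ and to the vertices $v_{ij}$, cut the triangle into 4-cycles.

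The difficulty is that these paths may have length of order $\log n$, whereas each 4-cycle is only known to bound a constant number of disjoint discs. So the discs along a path may share vertices. We do not try to prevent this. Instead, we follow a walk until some vertex first appears in two discs, and close it up there with one extra 4-cycle. This produces a single good cycle, and the sampling argument of \cite{KPTZ} then shows that almost every path $y_iwy_j$ lies on one.

The extra 4-cycle has to be filled in a new way. A counting argument with polynomial room does this, provided that the discs avoid a certain set of slightly more than $n^{5/2}$ triples. To find such discs we use the same idea a second time, inside the graphs $\cH_u\cap\cH_y$.

\section{Partitions and closed walks}\label{sect:graphs}

\subsection{Connecting through a random set}
The first lemma is a transitive form of the admissibility lemma of \cite{KPTZ}. Its use of a random order and a random radius is borrowed from \cite{CKR}.

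\begin{lemma}\label{lemma:partition}
Let $G$ be a graph on at most $n$ vertices, and let $U$ contain each vertex independently with probability $q$. Using additional independent randomness, one can define a partition of $V(G)$ and a set $F\subset E(G)$ with the following properties.
\begin{enumerate}
\item Any two vertices outside $U$ in the same part are joined by a path with at least $3$ and at most $\ell$ vertices, whose interior lies in $U$.
\item Conditioned on $U$, each edge lies in $F$ with probability $O(1/\log n)$.
\item The expected number of edges outside $F$ joining different parts is at most $2n/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order $V(G)$ at random and choose $J$ uniformly from $\{1,\dots,(\log n)^2\}$. Let $S_j(z)$ be the set of last vertices of those walks in $G[U]$ that start in $N(z)$ and have at most $j$ vertices. Let $\rho_j(z)$ be the least element of $S_j(z)$, or $\infty$ if this set is empty. Put two vertices in the same part if they have the same finite value of $\rho_J$; the other vertices form singletons. Then (1) holds.

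If $S_1(z)\ne\emptyset$, then the expected number of $j$ with $\rho_j(z)\ne\rho_{j+1}(z)$ is $\sum_j(1-|S_j(z)|/|S_{j+1}(z)|)\le\log n$; otherwise there is no such $j$. So (2) holds for the set $F$ of edges having an end $z$ with $\rho_J(z)\neq\rho_{J+1}(z)$.

The expected number of edges having an end with no neighbor in $U$ is at most $\sum_z\deg(z)(1-q)^{\deg(z)}\le n/q$. Any other edge counted in (3) can be written as $az$ with $\rho_J(z)<\rho_{J+1}(a)$. Then $z\notin U$, and adding $z$ to $U$ would change $\rho_{J+1}(a)$. Call $z\in N(a)$ \emph{pivotal} if the sets $U\cup\{z\}$ and $U\setminus\{z\}$ give different values of $\rho_{J+1}(a)$. At most one pivotal vertex lies in $U$, because a shortest walk in $G[U]$ from $N(a)$ to $\rho_{J+1}(a)$ meets $N(a)$ only once. Being pivotal is independent of lying in $U$, so the expected number of pivotal vertices is at most $1/q$. Summing over $a$ gives (3).
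\end{proof}

\subsection{Closed walks with prescribed turns}
Let $\mu$ be a probability measure on the edges of a bipartite graph with classes $A$ and $B$. An \emph{$A$-cherry} is a walk $(b,a,b')$ with $a\in A$, where possibly $b=b'$. Let $\mu_A$ be the distribution obtained by choosing $a$ from the marginal of $\mu$, and then $b$ and $b'$ independently from $\mu$ conditioned on $a$. Define $B$-cherries and $\mu_B$ in the same way. All our sets of cherries are closed under reversal.

\begin{lemma}\label{lemma:walk}
For all $\alpha>0$ and $t\geq 2$ there is $d_0=d_0(\alpha,t)\ge3$ with the following property. Let $d_0\le d\le n$ and $|B|\le n^4$. Let $\cB$ be a set of $A$-cherries with $\mu_A(\cB)\ge\alpha$, let $\cF$ be a set of $B$-cherries with $\mu_B(\cF)\le\alpha/(4d)$, and for each $b\in B$ let $J_b$ be a $K_t$-free graph on $N(b)$. Then there is a closed walk of positive length at most $100t\log n/\log d$ such that all its $A$-cherries lie in $\cB$, and none of its $B$-cherries $(a,b,a')$ lies in $\cF$ or has $aa'\in J_b$.
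\end{lemma}

\begin{proof}
Take $N=n^5$ independent samples from $\mu_A$. Each has a first end and a second end in $B$. At each $b$, split the first ends located at $b$, in the order of sampling, into groups of size $d$ and at most one smaller group. Do the same separately for the second ends. There are at most $4N/d$ groups.

Two ends in a group at $b$ determine a $B$-cherry, which is distributed as $\mu_B$ conditioned on $b$. Discard a sample if it is not in $\cB$, or if one of its ends forms a member of $\cF$ with another end in its group. In expectation at least $\alpha N-2Nd\mu_B(\cF)\ge\alpha N/2$ samples remain. Fix an outcome in which this many remain.

Let $d'=\lfloor d^{1/(2t)}\rfloor$. By Ramsey's theorem, all but at most $(d')^t\le\sqrt d$ ends in a group at $b$ can be split into \emph{cells} of size $d'$, such that the middle vertices of the samples in a cell span no edge of $J_b$. Discard the at most $4N/\sqrt d\le \alpha N/4$ samples with a leftover end. The remaining samples form a loopless multigraph on at most $2N/d'$ cells with at least $\alpha N/4$ edges. It has a subgraph of minimum degree at least $\alpha d'/8\ge d^{1/(3t)}+1$, and so it has a cycle of length at most $50t\log n/\log d$ (possibly two parallel edges). The cherries along this cycle form the required walk.
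\end{proof}

\subsection{Paths without conflicts}
The next lemma is a variant of a result of Janzer \cite{J20}. We follow his method, with walks weighted by degrees as in \cite{JS,KLLT}.

\begin{lemma}\label{lemma:block}
Let $0<\gamma<1$, let $n$ be large in terms of $\gamma$, and let $\sigma,\Delta\ge1$. Let $\Gamma$ be a loopless multigraph with at most $n^3$ vertices and at least $\sigma\Delta n^{3+\gamma}$ edges. Suppose that each edge \emph{blocks} a set of edges, which includes itself and contains at most $\Delta$ edges at any one vertex, and a set of at most $\sigma$ vertices, which does not include its ends. Then there are an edge $e$ and a path of length at most $10/\gamma$ between the ends of $e$, such that $e$ blocks no edge or vertex of the path, and no edge of the path blocks another.
\end{lemma}

\begin{proof}
We may assume that the minimum degree is at least $\sigma\Delta n^\gamma$. If some edge fails to block a parallel edge, we are done, so all multiplicities are at most $\Delta$. Say that a directed edge is \emph{bad for $e$} if $e$ blocks it or its head. From any vertex, the simple random walk takes a step that is bad for $e$ with probability at most $\beta=2n^{-\gamma}$.

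Call a closed walk \emph{spoilt} if one of its edges blocks a vertex of the walk or an edge in another position. If a closed walk is not spoilt, then deleting one edge $e$ from it leaves a walk that contains a suitable path. So suppose that all closed walks of length $2j$ are spoilt for $1\le j\le\lceil4/\gamma\rceil$.

Let $P$ be the transition matrix. The function $g_j(b,a)=P^j(b,a)/\deg(a)$ is symmetric. Weight each closed walk by the product of the probabilities of its steps. The total weight of the closed walks of length $2j$ is
$$h_j=\operatorname{tr}P^{2j}=\sum_{a,b}\deg(a)\deg(b)g_j(b,a)^2\ge1.$$
After a rotation and possibly a reflection, step $j+1$ of a spoilt walk is bad for one of the first $j$ edges. For a directed edge $f$ from $a$ to $a'$, let $\omega(b,f)$ be the probability that the random walk from $b$ takes $f$ as step $j+1$ and that $f$ is bad for an earlier edge. Then $\omega(b,f)\le g_j(b,a)$, and the sum of $\omega(b,f)$ over all $f$ leaving $a$ is at most $j\beta\deg(a)g_j(b,a)$. By the Cauchy--Schwarz inequality,
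$$h_j\le4j\sum_{b,f}\deg(b)\,\omega(b,f)\,g_{j-1}(b,a')\le4j\,(j\beta h_j)^{1/2}\,h_{j-1}^{1/2}.$$
Hence $h_j\le16j^3\beta h_{j-1}$. Since $h_0\le n^3$, this gives $h_{\lceil4/\gamma\rceil}<1$, a contradiction.
\end{proof}

\section{Filling squares}\label{sect:squares}

\subsection{The setting}
Let $\cK$ be the complete 3-partite 3-uniform hypergraph with classes of size $T\ge2$, and put $t=3T$. The barycentric subdivision of $\cS$ is a subcomplex of $\cK$ for large $T$, so it suffices to prove Theorem \ref{thm:main} for $\cK$. Set
$$\epsilon=\frac1{300T^3},\qquad\gamma=\frac{\epsilon}{100},\qquad L=\frac{200t}{\gamma},\qquad k=24L^2T^3,\qquad r=5Lt.$$

Every 3-uniform hypergraph has a 3-partite subhypergraph with at least $2/9$ of its edges. Until the end of Section \ref{sect:proof}, \emph{we assume that $\cH$ is 3-partite, has $n$ vertices and at least $Cn^{5/2}$ edges, and contains no subdivision of $\cK$ with at most $s$ vertices.} We shall reach a contradiction when $C$ is large in terms of $T$, and $n$ is large in terms of $C$. This proves the theorem, as increasing $c$ makes it vacuous for small $n$. A quantity is \emph{negligible} if, uniformly in $\cH$, it can be made smaller than any given constant by taking first $C$ and then $n$ large.

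Partition $V(\cH)$ into $V_0,V_1,\dots,V_k$ by placing each vertex independently in $V_0$ with probability $0.99$, and otherwise in a uniformly random other part. With probability at least $0.9$, the set $V_0$ spans at least half of the edges. In this case, repeatedly delete from $\cH[V_0]$ all edges through a pair that lies in fewer than $C\sqrt n/2$ edges. We are left with a hypergraph $\cH_0$ with at least $Cn^{5/2}/4$ edges, in which each set $N(a,b)=\{z:abz\in\cH_0\}$ is empty or has size at least $C\sqrt n/2$.

Let $(x,w,y)$ be a uniformly random ordered edge of $\cH_0$, and choose $u\in N(x,w)$ and $v\in N(x,y)$ uniformly and independently. Thus $uwyv$ is a walk in the link of $x$. The vertices $u,y$ lie in one class of the 3-partition, and $v,w$ lie in another. We use the following facts.
\begin{itemize}
\item[(P1)] Each value of $(x,u,w,y)$ has probability at most $2/(C^2n^3)$.
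\item[(P2)] The distribution of $(x,u,w,y)$ is invariant under exchanging $x$ and $w$.
\item[(P3)] The tuples $(x,u,w,y,v)$ and $(x,v,y,w,u)$ have the same distribution.
\end{itemize}
By (P1), if one coordinate of $(x,u,w,y)$ is resampled conditionally on the other three, then it keeps its value with probability at most $2/C^2$.

For each unordered pair $\{u,y\}$, apply Lemma \ref{lemma:partition} to $\cH_u\cap\cH_y$ with each of the sets $V_1,\dots,V_k$. Let $\equiv_{uy}$ be the equivalence relation on $V_0\setminus\{u,y\}$ given by the common refinement of these $k$ partitions. By (P1) and parts (2) and (3) of the lemma, we can fix $V_0,\dots,V_k$ and all these relations so that $\cH_0$ is as above and
\begin{equation}\label{eq:equiv}
\PP(u\ne y\text{ and }x\equiv_{uy}w)\ge1-O(k^2/C^2)-o(1).
\end{equation}

\subsection{Good, flexible and free squares}
A \emph{square} is a cyclic sequence of four distinct vertices of $V_0$. A \emph{filling} of a square is a disc bounded by it and cut into polygons, such that the vertices are distinct vertices of $\cH$, the edges form a simple graph, and every edge not on the boundary has an interior end.

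\begin{definition}
A square is
\begin{itemize}
\item \emph{good} if it can be written as $(u,p,y,p')$ with $p\equiv_{uy}p'$;
\item \emph{flexible} if, for every set $Z$ of at most $s$ vertices, it has a filling with at most $4L$ faces, each an edge of $\cH$ or a good square, whose interior vertices lie in $V_0\setminus Z$;
\item \emph{free} if, for every set $Z$ of at most $s$ vertices, it has a filling by edges of $\cH$ with at most $(\log n)^4$ vertices, whose interior vertices avoid $Z$.
\end{itemize}
\end{definition}

Good squares are flexible. If a square is not flexible, or not free, we call a set $Z$ showing this a \emph{witness}. We can afford boundedly many flexible squares and polylogarithmically many free ones.

\begin{lemma}\label{lemma:assemble}
There is no subdivision of $\cK$ into at most $(\log n)^5$ polygons with the following properties: its vertices are distinct elements of $V_0$, its edges form a simple graph, and every face is an edge of $\cH$ or a free square, except for at most $6LT^3$ flexible squares.
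\end{lemma}

\begin{proof}
Given such a subdivision, fill the flexible squares one by one, always avoiding the vertices used so far. This creates at most $k$ good squares. Assign to them different sets among $V_1,\dots,V_k$, and fill each with the suspension of a path through its set, as given by Lemma \ref{lemma:partition}(1). Finally, fill the free squares one by one, again avoiding all used vertices. We obtain a subdivision of $\cK$ in $\cH$ with $O((\log n)^9)\le s$ vertices, contrary to our assumption.
\end{proof}

\subsection{Cliques}
A \emph{node} is an ordered triple of distinct vertices of $V_0$. For $\tau\subset V_0\setminus\{u,y\}$, the nodes of $(u,y,\tau)$ are the triples $(u,y,p)$ with $p\in\tau$. A family of such objects is \emph{disjoint} if no node belongs to two members. Given a 3-uniform hypergraph $\cE$ on $V(\cH)$, call $(u,y,\tau)$ an \emph{$\cE$-clique} if $\tau$ is a $t$-element subset of one class of $\equiv_{uy}$, and $ypp'\in\cE$ for all distinct $p,p'\in\tau$. We call $u$ its \emph{apex}.

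\begin{lemma}\label{lemma:cliques}
If $|\cE|\le n^{5/2+\epsilon}$, then every disjoint family of $\cE$-cliques has fewer than $n^{3-\epsilon}$ members.
\end{lemma}

\begin{proof}
Suppose that a disjoint family has at least $n^{3-\epsilon}$ members. Let $P(y,p,p')$ be the set of apexes of the members $(u,y,\tau)$ with $p,p'\in\tau$.

\begin{claim}\label{claim:pages}
There are at most $n^{3+2\gamma}$ tuples $(y,\{p,p'\},u,u')$ such that $u,u'\in P(y,p,p')$ are distinct and $(u,p,u',p')$ is not flexible.
\end{claim}

\begin{proof}
Regard each such tuple as an edge with label $y$ between the nodes $(u,u',p)$ and $(u,u',p')$. By disjointness, each label occurs at most $t$ times at any node. If $Z$ is a witness for the square, let this edge block all edges with label in $Z\cup\{y,p,p'\}$, and all nodes $(u,u',z)$ with $z\in Z\setminus\{p,p'\}$.

If the claim fails, then Lemma \ref{lemma:block} gives an edge and a path between its ends, say through the nodes $(u,u',p_i)$, $0\le i\le j\le L$, with labels $y_1,\dots,y_j$. The vertices $u,u',p_i,y_i$ are distinct. The good squares $(u,p_{i-1},y_i,p_i)$ and $(u',p_{i-1},y_i,p_i)$ form a filling of $(u,p_0,u',p_j)$ whose interior vertices avoid its witness, a contradiction.
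\end{proof}

Let $h=n^{1/2+3\epsilon}$. Discard a member $(u,y,\tau)$ if one of the following holds for some distinct $p,p'\in\tau$, where $P=P(y,p,p')$ refers to the original family:
\begin{itemize}
\item $|P|<n^{1/3}$;
\item $(u,p,u',p')$ is not flexible for more than $|P|/(2T)$ vertices $u'\in P\setminus\{u\}$;
\item the pair $yp$ lies in more than $h$ edges of $\cE$.
\end{itemize}
This discards $O(n^{17/6+\epsilon}+n^{8/3+2\gamma}+n^{3-2\epsilon})$ members, so at least $n^{3-\epsilon}/2$ survive.

It suffices to find a vertex $y$, an injection of $V(\cK)$ into $V_0$, and for each triangle $D$ of $\cK$ a survivor $(u_D,y,\tau_D)$ with $\tau_D$ containing the image of $D$, such that the apexes $u_D$ are distinct and lie outside the image of $\cK$. Indeed, each side $pp'$ of a triangle lies in $T$ triangles. So at least $n^{1/3}/2-T$ vertices $u'$ make $(u_D,p,u',p')$ flexible for all of them, and we can choose a new such vertex $u'$ for every side. Placing $u'$ at the midpoint of $pp'$ and $u_D$ at the center of $D$ cuts each triangle into three flexible squares, as in \cite{KLNS}. This contradicts Lemma \ref{lemma:assemble}.

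If there is a survivor $(u,y,\tau)$ such that each triple in $\tau$ is contained in at least $t^4$ survivors with the same $y$, then we map $V(\cK)$ onto $\tau$ and choose the apexes greedily. Otherwise, let each survivor select a triple for which this fails. We obtain at least $n^{3-\epsilon}/(2t^4)$ different pairs $(y,\text{triple})$. Give each of them the apex of one survivor that selected it. For fixed $y$, different triples with the same apex are then disjoint.

As long as some $y$ and $\{p,p'\}$ occur together in at least one but fewer than $n^{1/2-3\epsilon}$ of these pairs, delete those pairs. This deletes at most $3n^{3-2\epsilon}$ pairs. So for some $y$ a nonempty 3-uniform hypergraph $\mathcal T$ remains. Put $\kappa=n^{-6\epsilon}$, and call two vertices adjacent if they lie in an edge of $\mathcal T$. Every vertex has at most $h$ neighbors, and every adjacent pair lies in at least $\kappa h$ edges.

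Let $X$ be the neighborhood of a non-isolated vertex. Then $\kappa h\le|X|\le h$, and at least $(\kappa h)^3$ ordered edges $(a,a',b)$ have $a,a'\in X$. Let $d(b)$ be the number of neighbors of $b$ in $X$, so that $\sum_bd(b)\le h^2$. The set $Y=\{b:d(b)\ge\kappa^3h/2\}$ has at most $2h/\kappa^3$ elements, and at most $\sum_{b\notin Y}d(b)^2\le(\kappa h)^3/2$ of these ordered edges have $b\notin Y$. Hence $W=X\cup Y$ spans at least $\kappa^{12}|W|^3/54\ge n^{-73\epsilon}|W|^3$ ordered edges.

Three applications of Jensen's inequality, as in \cite{E64}, give at least $n^{-73\epsilon T^3}|W|^t\ge n^{-1/4}|W|^t$ homomorphisms from $\cK$ to $\mathcal T[W]$. Only $O(|W|^{t-1})$ of them fail to be injective, or give two triangles the same apex, or contain the apex of a triangle in their image. Since $|W|\ge n^{1/3}$, some homomorphism is as required.
\end{proof}

\subsection{Finding free squares}
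Let $G_{uy}$ be the graph on $V_0\setminus\{u,y\}$ formed by the edges $pp'$ of $\cH_u\cap\cH_y$ with $p\equiv_{uy}p'$. A \emph{theta} with \emph{poles} $p,p'$ is a union of $r$ internally disjoint paths from $p$ to $p'$, each with at least $3$ and at most $\ell$ vertices. We use the same symbol for a theta and its vertex set. Call $(u,y,\Theta)$ an \emph{$\cE$-obstacle} if $\Theta$ is a theta in $G_{uy}$ with poles $p,p'$ such that $ypp'\in\cE$ and the square $(u,p,y,p')$ is not free.

\begin{lemma}\label{lemma:free}
If $|\cE|\le n^{5/2+3\gamma}$, then every disjoint family of $\cE$-obstacles has fewer than $n^{3-3\gamma}$ members.
\end{lemma}

\begin{proof}
Suppose that a disjoint family has at least $n^{3-3\gamma}$ members; it has at most $n^3$. Say that a $t$-element set $\tau$ is \emph{popular at} a vertex $a$ if at least $n^{1/2-\epsilon/2}$ members $(u,y,\Theta)$ have $a\in\{u,y\}$ and $\tau\subset\Theta$. Let $\cE'$ consist of all triples $app'$ such that $p,p'$ lie in a set that is popular at $a$. Then $|\cE'|=O(\ell^tn^{5/2+\epsilon/2})\le n^{5/2+\epsilon}$. If $\tau\subset\Theta$ is popular at $y$ or at $u$, then $(u,y,\tau)$ or $(y,u,\tau)$ is an $\cE'$-clique. By Lemma \ref{lemma:cliques}, at most $2n^{3-\epsilon}$ members contain such a set. Discard them. The remaining family has the following property.
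\begin{itemize}
\item[$(*)$] For every vertex $a$ and every set $Z$ with $|Z|\le2s$, at most $(2s)^tn^{1/2-\epsilon/2}\le n^{1/2-30\gamma}$ members $(u,y,\Theta)$ have $a\in\{u,y\}$ and $|\Theta\cap Z|\ge t$.
\end{itemize}

For a member $f=(u,y,\Theta)$, let $Z_f$ be the union of $\Theta\cup\{u,y\}$ and a witness that its square is not free. By convexity, there are at least $n^{7/2-9\gamma}/12$ ordered pairs of members $f=(u,y,\Theta)$, $f'=(u',y,\Theta')$ with the same $y$ and the same poles $p,p'$. By disjointness and $(*)$, all but $O(n^{7/2-30\gamma})$ of them satisfy
\begin{equation}\label{eq:pair}
u'\notin Z_f\qquad\text{and}\qquad|\Theta'\cap Z_f|<t.
\end{equation}
Regard each pair satisfying \eqref{eq:pair} as an edge $e$ with label $y$ between the nodes $(u,u',p)$ and $(u,u',p')$, and put $Z_e=Z_f\cup\Theta'\cup\{u'\}$. Let $e$ block the nodes $(u,u',z)$ with $z\in Z_e\setminus\{p,p'\}$. Let it also block every edge whose label is in $Z_e$, and every edge one of whose two thetas has at least $t$ vertices in $Z_e$. An edge at a given node is determined by its label. So, by $(*)$, at most $3n^{1/2-30\gamma}$ edges at any node are blocked by $e$.

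Lemma \ref{lemma:block} now gives an edge $e=(f,f')$ as above and a path between its ends, say through the nodes $(u,u',p_i)$, $0\le i\le j\le L$, with labels $y_1,\dots,y_j$. The vertices $u,u',y,p_i,y_i$ are distinct, and the squares
$$(u',p,y,p'),\qquad(u,p_{i-1},y_i,p_i),\qquad(u',p_{i-1},y_i,p_i)\qquad(1\le i\le j)$$
form a filling of $(u,p,y,p')$ whose interior vertices avoid $Z_f$. Each of these squares comes with a theta. By \eqref{eq:pair} and the definition of blocking, each of these thetas has fewer than $t$ vertices in $Z_f$ and fewer than $t$ vertices in any other one. As $r>(2L+1)t+2L+4$, each theta contains one of its $r$ paths whose interior avoids $Z_f$, the other thetas, and all vertices of the filling. The suspensions of these paths fill $(u,p,y,p')$ with $O(\ell)$ vertices and with interior avoiding $Z_f$. This contradicts the choice of $Z_f$.
\end{proof}

\subsection{Finding flexible squares}
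The next lemma supplies the extra square with which we close a walk. A \emph{collision} is a tuple $(x,u,v,y,y',z)$ of distinct vertices of $V_0$ such that
$$xyv,\ xy'v\in\cH,\qquad z\equiv_{uy}x,\qquad z\equiv_{uy'}x.$$
Its \emph{traces} are the quadruples $(z,y,x,v)$, $(z,y,u,v)$, $(z,y',x,v)$ and $(z,y',u,v)$.

\begin{lemma}\label{lemma:collision}
There is a set $\cQ$ of at most $n^{3+2\gamma}$ quadruples such that $(z,y,v,y')$ is flexible for every collision $(x,u,v,y,y',z)$ with no trace in $\cQ$.
\end{lemma}

\begin{proof}
Among the collisions for which $(z,y,v,y')$ is not flexible, take a maximal family in which no two share a trace. Let $\cQ$ be the set of their traces. We only have to bound $|\cQ|$.

Regard each member as an edge between the nodes $(z,v,y)$ and $(z,v,y')$, with the two labels $x$ and $u$. Each label occurs at most once at any node. If $Z$ is a witness for the square, let the edge block all edges with a label in $Z\cup\{x,u,y,y'\}$, and all nodes $(z,v,b)$ with $b\in Z\setminus\{y,y'\}$. If $|\cQ|>n^{3+2\gamma}$, then Lemma \ref{lemma:block} gives an edge $e$ and a path of length at most $L$ between its ends.

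For any collision, the triangles $xyv$, $xy'v$ and the good squares $(u,z,y,x)$, $(u,z,y',x)$ form a filling of $(z,y,v,y')$ with interior vertices $x$ and $u$. The union of these fillings along the path is a filling of the square of $e$ with at most $4L$ faces. Its interior vertices avoid the witness, a contradiction.
\end{proof}

From now on we fix $\cQ$, and we let $\cE$ consist of all triples $zya$ such that $(z,y,a,v)\in\cQ$ for at least $n^{1/2-\gamma}$ vertices $v$. Then $|\cE|\le n^{5/2+3\gamma}$.

\section{Routes and bypasses}\label{sect:bypass}

We return to the random walk $uwyv$ in the link of $x$. Call a node \emph{heavy} if $(u,y,x)$ is equal to it with probability at least $n^{-3+\gamma}$. Let $\delta_{\cH}$ be the probability that $(u,y,x)$ is a heavy node. A \emph{$q$-random set} is a subset of $V_0$ that contains each vertex independently with probability $q$, and is independent of the walk.

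\subsection{Routes}
\begin{definition}
Let $u\ne y$ and $w\ne w'$. A \emph{route} for $(x,u,y,w,w')$ in $U\subset V_0$ is a sequence of at most $\ell$ distinct vertices $w=p_0,\dots,p_j=w'$ such that
\begin{enumerate}
\item $p_i\equiv_{uy}x$ for all $i$;
\item for $i<j$, either $p_ip_{i+1}\in\cH_u\cap\cH_y$ or the square $(u,p_i,y,p_{i+1})$ is free;
\item every interior vertex $p$ lies in $U\setminus\{x\}$ and satisfies $xyp\notin\cE$ and $uyp\notin\cE$.
\end{enumerate}
If $u=y$ or $w=w'$, there is no route.
\end{definition}

\begin{lemma}\label{lemma:route}
Fix $q,\delta\in(0,1)$, and suppose that $\delta_{\cH}\le\delta$. Let $w'$ be a conditionally independent copy of $w$ given $(x,u,y)$, and let $U$ be a $q$-random set. For large $C$ and $n$, the probability that $(x,u,y,w,w')$ has no route in $U$ is at most $4\delta$.
\end{lemma}

\begin{proof}
Take a maximal disjoint family of $\cE$-cliques and a maximal disjoint family of $\cE$-obstacles. Let $\cN$ consist of their nodes and of all nodes $(u,y,p)$ with $uyp\in\cE$. By Lemmas \ref{lemma:cliques} and \ref{lemma:free}, we have $|\cN|\le n^{3-2\gamma}$. So $(u,y,x)\in\cN$ has probability at most $\delta+o(1)$, and by (P2) the same holds for $(u,y,w)$ and $(u,y,w')$. Let $G'_{uy}$ be obtained from $G_{uy}$ by deleting every $p$ with $(u,y,p)\in\cN$.

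Split the vertices of each $G'_{uy}$ at random into $r+2$ sets, and apply Lemma \ref{lemma:partition} with each set. Let $\approx$ denote the common refinement of the resulting partitions. As in \eqref{eq:equiv}, we can fix these choices so that only with negligible probability is $xw$ an edge of $G'_{uy}$ with $x\not\approx w$. Distinct vertices $p\approx p'$ lie outside at least $r$ of the sets, so they are the poles of a theta in $G'_{uy}$. By the maximality of the family of obstacles,
\begin{equation}\label{eq:chord}
p\approx p'\text{ and }ypp'\in\cE\quad\Longrightarrow\quad(u,p,y,p')\text{ is free.}
\end{equation}
Call $(x,u,y,w,w')$ \emph{clean} if $u\ne y$, the pairs $xw$ and $xw'$ are distinct edges of $G'_{uy}$, and $w\approx x\approx w'$. This fails with probability at most $3\delta$ plus a negligible term.

Consider the bipartite graph whose class $A$ consists of the values of $(u,y,x)$ and whose class $B$ consists of separate copies of the values of $(u,y,w)$, with the distribution of $(x,u,w,y)$ on its edges. Then $\mu_A$ is the distribution of $(x,u,y,w,w')$. For a fixed set $U$, let $\cB$ consist of the clean $A$-cherries that have $x,w,w'\in U$ and have no route in $U$. We claim that $\mu_A(\cB)<\alpha:=\delta q^3/2$.

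Suppose not. Let $\cF$ be the set of $B$-cherries with equal ends, so $\mu_B(\cF)\le2/C^2$. For $b=(u,y,w)$, join $(u,y,x)$ and $(u,y,x')$ in $J_b$ if $xw,x'w\in G'_{uy}$ and $yxx'\in\cE$. This graph is $K_t$-free by the maximality of the family of cliques. Lemma \ref{lemma:walk} with $d=d_0(\alpha,t)$ gives a closed walk of length at most $100t\log n$. The pair $(u,y)$ is constant along it, so we view it as a walk in $G'_{uy}$. It never backtracks, and all its vertices lie in $U$ and in one class of $\approx$.

Take a shortest subwalk $z_0,\dots,z_j$ such that $j\ge2$ and either $z_0=z_j$ or $yz_0z_j\in\cE$. If $j=2$, then $z_1$ comes from $A$, by the choice of $\cF$ and $J_b$. So in any case some $z_i$ with $0<i<j$ comes from $A$. Consider the sequence
$$z_{i-1},z_{i-2},\dots,z_0,z_j,z_{j-1},\dots,z_{i+1},$$
where $z_0$ and $z_j$ are merged if they are equal. By minimality, its vertices are distinct and different from $z_i$, and $z_iyp\notin\cE$ for each interior vertex $p$. Also $uyp\notin\cE$, as $p$ lies in $G'_{uy}$. If $z_0\ne z_j$, then $(u,z_0,y,z_j)$ is free by \eqref{eq:chord}. Thus we have a route in $U$ for a member of $\cB$. This contradiction proves the claim.

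The existence of a route in $U$ does not depend on whether $x,w,w'$ lie in $U$. Averaging the claim over $U$, we get $q^3\,\PP(\text{clean and no route})\le\alpha$, and the lemma follows.
\end{proof}

\subsection{Bypasses}
A \emph{$(u,v)$-strip} is a sequence $(a_0,b_0),\dots,(a_j,b_j)$ of pairs of distinct vertices of $V_0\setminus\{u,v\}$, in which each pair arises from the previous one by replacing one entry with a vertex that has not occurred before. A step from $(a,b)$ to $(a',b)$ has the square $(u,a,b,a')$, and it is \emph{flat} if $uaa',baa'\in\cH$. A step from $(a,b)$ to $(a,b')$ has the square $(a,b,v,b')$, and it is \emph{flat} if $abb',vbb'\in\cH$.

\begin{definition}
Let $y\ne y'$. A \emph{bypass} for $(x,u,v,y,w,y')$ in $U\subset V_0$ is a $(u,v)$-strip with $j\le(\log n)^{9/2}$ steps such that
\begin{enumerate}
\item $b_0=y$, $b_j=y'$, $a_0\equiv_{uy}x$ and $a_j\equiv_{uy'}x$;
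\item all entries other than $y$ and $y'$ lie in $U\setminus\{w\}$;
\item every step is flat or has a free square, except for at most $L$ steps with flexible squares.
\end{enumerate}
If $y=y'$, there is no bypass.
\end{definition}

\begin{lemma}\label{lemma:bypass}
Fix $q\in(0,1)$. Let $y'$ be a conditionally independent copy of $y$ given $(x,u,w,v)$, let $U$ be a $q$-random set, and let $E$ be the event that $(x,u,v,y,w,y')$ has no bypass in $U$.
\begin{itemize}
\item[(a)] The probability that $E$ holds and both $(u,y,x)$ and $(u,y',x)$ are heavy is negligible.
\item[(b)] For every $\eta>0$ there is $\delta=\delta(T,q,\eta)>0$ such that if $\delta_{\cH}\le\delta$, then $\PP(E)\le\eta$ for large $C$ and $n$.
\end{itemize}
\end{lemma}

For the proof, let $\Gamma$ be the bipartite graph whose class $A$ consists of the values of $(x,u,v,w)$ and whose class $B$ consists of the values of $(x,u,v,y)$, with the distribution of $(x,u,w,y,v)$ on its edges. The triple $(x,u,v)$ is constant along walks in $\Gamma$, and we often suppress it. The tuple in the lemma is a random $A$-cherry $(y,w,y')$. A random $B$-cherry $(w,y,w')$ consists of the tuple in Lemma \ref{lemma:route} together with an independent uniform $v\in N(x,y)$. By (P3), exchanging $u$ with $v$ and $w$ with $y$ interchanges these two distributions. In particular, $\PP(y=y')\le2/C^2$.

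Call a $B$-cherry \emph{safe in $U'$} if $(x,u,y,w,w')$ has a route in $U'$ all of whose interior vertices $z$ satisfy
\begin{equation}\label{eq:safe}
z\ne v,\qquad(z,y,x,v)\notin\cQ,\qquad(z,y,u,v)\notin\cQ.
\end{equation}
Safe $A$-cherries are defined by the above exchange. The following claim is the heart of the argument.

\begin{claim}\label{claim:return}
Let $U_0,\dots,U_3$ be a partition of $U$. Let $y_0w_1y_1w_2\dots$ be an infinite periodic walk in $\Gamma$ with $w_i,y_i\in U_0$, $w_i\ne w_{i+1}$ and $y_i\ne y_{i+1}$ for all $i$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] The period is at most $L$, and $w_i\equiv_{uy_i}x\equiv_{uy_i}w_{i+1}$ and $y_{i-1}\equiv_{vw_i}x\equiv_{vw_i}y_i$ for all $i$.
\item[(b)] The period is at most $100t\log n$, all $B$-cherries of the walk are safe in $U_1$, and all its $A$-cherries are safe in both $U_2$ and $U_3$.
\end{itemize}
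Then some $A$-cherry of the walk has a bypass in $U$.
\end{claim}

\begin{proof}
In case (a), let $R_i=(w_i,w_{i+1})$ and $R_i'=(y_{i-1},y_i)$. In case (b), let $R_i$ be a route from $w_i$ to $w_{i+1}$ showing safety in $U_1$. Let $R_i'$ be a route from $y_{i-1}$ to $y_i$ showing safety in $U_2$ if $i$ is even, and in $U_3$ if $i$ is odd.

Form an infinite sequence of pairs as follows. Start from $(w_1,y_0)$, move the second entry along $R'_1$, then the first entry along $R_1$, then the second along $R'_2$, and so on. No entry equals $u$ or $v$. No vertex occurs both as a first and as a second entry, because the $w_i$ and the $y_i$ lie in different classes of $\cH$ and the sets $U_0,\dots,U_3$ are disjoint. In case (a) all steps have good squares. In case (b) every step is flat or has a free square.

Take a shortest segment of this sequence in which some vertex $z$ occurs in the first and last pairs but not in all pairs. It is no longer than the part corresponding to one period of the walk. By minimality, $z$ occurs only in the first and last pairs, and the occurrences of every other vertex in the segment are consecutive. The other entries of the first and last pairs are different. Indeed, otherwise that entry would be constant on the segment, and $z$ would be repeated within a single $R_i$ or $R_i'$. There are four possibilities.
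\begin{enumerate}
\item $z=w_i=w_j$ with $j\ge i+2$, and the segment runs from $(z,y_i)$ to $(z,y_{j-1})$. The square $(z,y_i,v,y_{j-1})$ is good, since $y_i\equiv_{vz}x\equiv_{vz}y_{j-1}$.
\item $z$ is interior to $R_i$ and $R_j$ with $j>i$, and the segment runs from $(z,y_i)$ to $(z,y_j)$. By \eqref{eq:safe}, the tuple $(x,u,v,y_i,y_j,z)$ is a collision with no trace in $\cQ$. So $(z,y_i,v,y_j)$ is flexible.
\item $z=y_i=y_j$ with $j\ge i+2$, and the segment runs from $(w_{i+1},z)$ to $(w_j,z)$. The square $(u,w_{i+1},z,w_j)$ is good.
\item $z$ is interior to $R_i'$ and $R_j'$, and the segment runs from $(w_i,z)$ to $(w_j,z)$. Here $j\ge i+2$ by parity. As in (2), the collision $(x,v,u,w_i,w_j,z)$ shows that $(u,w_i,z,w_j)$ is flexible.
\end{enumerate}
So one more step, whose square is flexible, closes the segment into a cyclic sequence in which the occurrences of every vertex are consecutive.

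In all four cases $w_{i+1}\ne z$, and the segment contains the whole block of pairs in which the second entry moves along $R'_{i+1}$. This block consists of all occurrences of $w_{i+1}$ in the segment, and no other vertex occurs throughout it. Deleting the block from the cyclic sequence therefore leaves a strip that avoids $w_{i+1}$. It runs from a pair $(a,y_{i+1})$ to a pair $(a',y_i)$. Here $a$ lies on $R_{i+1}$, and $a'$ lies on $R_i$ or, in case (3), equals $w_j$. Hence $a\equiv_{uy_{i+1}}x$ and $a'\equiv_{uy_i}x$. The strip has at most $L$ steps in case (a), and at most $100t\ell\log n$ steps in case (b). Read backwards, it is a bypass for $(y_i,w_{i+1},y_{i+1})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:bypass}]
Split $U$ into $U_0,\dots,U_3$ by assigning each vertex uniformly and independently. For a fixed cherry with $y\neq y'$, the existence of a bypass in $U$ is independent of the event $y,w,y'\in U_0$, which has probability $(q/4)^3$. Let $\alpha>0$ be a constant. We apply Lemma \ref{lemma:walk} with empty graphs $J_b$.

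(a) For fixed $U_0,\dots,U_3$, let $\cB$ be the set of $A$-cherries with no bypass in $U$ for which $y,w,y'\in U_0$, both $(u,y,x)$ and $(u,y',x)$ are heavy, and
\begin{equation}\label{eq:typical}
y\ne y',\qquad w\equiv_{uy}x,\qquad w\equiv_{uy'}x,\qquad y\equiv_{vw}x\equiv_{vw}y'.
\end{equation}
Let $\cF$ be the set of $B$-cherries $(w,y,w)$ with $(u,y,x)$ heavy. By (P1), we have $\mu_B(\cF)\le n^{-\gamma}$. If $\mu_A(\cB)\ge\alpha$, then Lemma \ref{lemma:walk} with $d=n^{\gamma/2}$ gives a closed walk of length at most $L$, and Claim \ref{claim:return}(a) gives a bypass for a member of $\cB$. So $\mu_A(\cB)<\alpha$ always. By \eqref{eq:equiv} and (P3), the conditions \eqref{eq:typical} fail with negligible probability. Hence the probability in (a) is at most $\alpha(4/q)^3$ plus a negligible term, and $\alpha$ was arbitrary.

(b) By Lemma \ref{lemma:route}, a random $B$-cherry has a route in $U_1$ with probability at least $1-4\delta$. Choose the route before revealing $v$. By condition (3) for routes and the definition of $\cE$, at most $\ell(1+2n^{1/2-\gamma})=o(\sqrt n)$ values of $v$ violate \eqref{eq:safe}. So the cherry is safe in $U_1$ with probability at least $1-5\delta$. The same holds for a random $A$-cherry and each of $U_2$ and $U_3$.

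Let $\cF$ be the set of $B$-cherries that are not safe in $U_1$. Let $\cB$ be the set of $A$-cherries with $y,w,y'\in U_0$ that are safe in $U_2$ and $U_3$ but have no bypass in $U$. Put $d=d_0(\alpha,t)$. By Markov's inequality, $\mu_B(\cF)\le\alpha/(4d)$ with probability at least $1-20d\delta/\alpha$. Whenever this happens, Lemma \ref{lemma:walk} and Claim \ref{claim:return}(b) show that $\mu_A(\cB)<\alpha$. Therefore
$$(q/4)^3\,\PP(E\text{ and }y\ne y')\le\alpha+20d\delta/\alpha+10\delta.$$
Choosing first $\alpha$ and then $\delta$ small completes the proof.
\end{proof}

\section{Arbitrary complexes --- Upper bound}\label{sect:proof}

It remains to choose the vertices of $\cK$ and to fill each triangle with three bypasses.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Label the vertices of $\cK$ by $1,\dots,t$. Choose $(x,w,v)$ as in the random walk, and make the following further choices.
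\begin{itemize}
\item Choose $y_1,\dots,y_t$ independently from the distribution of $y$ given $(x,w,v)$.
\item Independently for each side $e=ij$ of a triangle of $\cK$, choose $v_e$ from the distribution of $v$ given $(x,w,y_i,y_j)$.
\item Independently for each triangle $D$ of $\cK$, choose $u_D\in N(x,w)$ uniformly.
\end{itemize}
Call the vertices $y_i,v_e,u_D$ \emph{branch vertices}. In the random walk, $u$ is independent of $(y,v)$ given $(x,w)$. So for each side $e=ij$ of $D$, the tuple $(x,u_D,v_e,y_i,w,y_j)$ has the distribution considered in Lemma \ref{lemma:bypass}.

We first check that the branch vertices are distinct except with negligible probability. A coincidence involving some $u_D$ has probability $o(1)$. We have $\PP(y_i=y_j)\le2/C^2$, and $y_i$ and $v_e$ lie in different classes. It remains to consider $v_e=v_{e'}$, where $e=ij\ne e'$. Condition on $(x,w)$, put $d=|N(x,w)|$, and let $\pi$ be the conditional distribution of $v$. Each value of $(y,v)$ has probability at most $2/(Cd\sqrt n)$. Hence, if $\pi(b)\ge1/(Cn)$, then for all $a,a'$,
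$$\PP(y_i=a,\ y_j=a',\ v_e=b)\le\frac{4}{C^2d^2n\,\pi(b)}\le\frac4{Cd^2}.$$
The other values of $b$ have total probability at most $1/C$. There are $d^2$ choices of $(a,a')$, and $v_{e'}$ is independent of $v_e$ given $(y_i,y_j)$. Therefore $\PP(v_e=v_{e'})\le5/C$.

There are $M=3T^3$ pairs $(D,e)$ with $e$ a side of $D$. Independently of the above, choose disjoint sets $U_{D,e}\subset V_0$ by placing each vertex in each of them with probability $q=1/(2M)$, and in none with probability $1/2$. Say that we \emph{succeed} if the branch vertices are distinct and lie outside all these sets, and for every $(D,e)$ with $e=ij$ the tuple $(x,u_D,v_e,y_i,w,y_j)$ has a bypass in $U_{D,e}$. There are at most $2M$ branch vertices. So, whatever they are, they lie outside all the sets with probability at least $4^{-M}$.

Let $\eta=4^{-M}/(2M)$, and let $\delta$ be given by Lemma \ref{lemma:bypass}(b). It depends only on $T$. If $\delta_{\cH}\le\delta$, then we succeed with probability at least $4^{-M}-M\eta$ minus a negligible term. Suppose instead that $\delta_{\cH}>\delta$. Given $(x,w,v)$, all the $y_i$ and $u_D$ are independent. By Jensen's inequality, all nodes $(u_D,y_i,x)$ are heavy with probability at least $\delta^{tT^3}$. By Lemma \ref{lemma:bypass}(a), we then succeed with probability at least $4^{-M}\delta^{tT^3}$ minus a negligible term. In both cases, we succeed with positive probability for large $C$ and $n$.

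Fix a successful outcome and a triangle $D=ijm$. Concatenate its three bypasses in the order $y_i\to y_j\to y_m\to y_i$. At $y_i$, one bypass ends with a pair $(a,y_i)$ and the next starts with a pair $(a',y_i)$. The vertices $a$ and $a'$ lie in different sets $U_{D,e}$, and both are equivalent to $x$ under $\equiv_{u_Dy_i}$. So the step between these pairs has the good square $(u_D,a,y_i,a')$. The same holds at $y_j$ and $y_m$.

We now have a cyclic sequence of pairs in which the occurrences of each vertex are consecutive. Place the first entries in order on a circle, and the second entries in order on a larger concentric circle. Draw the pairs as non-crossing arcs between the circles. Put $u_D$ at the center and join it to all first entries. For each side $e$ of $D$, put $v_e$ outside and join it to the second entries of the bypass belonging to $(D,e)$. The circles themselves are not drawn. The result is a plane graph whose bounded faces are exactly the squares of the steps, and whose outer boundary is the hexagon $y_iv_{ij}y_jv_{jm}y_mv_{mi}$.

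Cut the square of every flat step into its two edges of $\cH$. The new diagonal has an end in $U_{D,e}$, because $y_i$ and $y_j$ lie in the same class and so in no common edge of $\cH$. The discs obtained for different $D$ have disjoint sets of interior vertices, and every edge not on a boundary hexagon has an interior end. Their union is therefore a subdivision of $\cK$ whose edges form a simple graph. It has $O((\log n)^{9/2})$ faces. All of them are edges of $\cH$ or free squares, except for at most $M(L+1)\le6LT^3$ flexible squares. This contradicts Lemma \ref{lemma:assemble}.
\end{proof}

\section{Concluding remarks}

The subdivision in Theorem \ref{thm:main} cannot have bounded size, even for the sphere \cite{KLNS}. We have not tried to optimize the power of $\log n$ or the constant $c$. Our subdivisions may have vertices of large degree, so the proof does not settle the conjecture of \cite{KPTZ} that $O(n^{5/2})$ edges force a sphere of bounded degree. It is natural to ask for this in general.

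\begin{conjecture}
For every finite two-dimensional complex $\cS$ there are $c$ and $\Delta$ such that every 3-uniform hypergraph with $n$ vertices and at least $cn^{5/2}$ edges contains a subdivision of $\cS$ with maximum degree at most $\Delta$.
\end{conjecture}

In dimension $d\ge3$, Long, Narayanan and Yap \cite{LNY} showed that a single exponent smaller than $d+1$ works for all $d$-dimensional complexes. For the $d$-sphere, $O(n^{d+1-2^{1-d}})$ edges suffice \cite{NP}. By convexity, a uniform hypergraph of density $p\ge n^{-1/2}$ has two vertices whose links intersect in density $\Omega(p^2)$. Applying this $d-2$ times and then using Theorem \ref{thm:main} gives the same bound for the $(d-2)$-fold suspension of every two-dimensional complex. We do not know whether it holds for all complexes, even when $d=3$.

\end{document}
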